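\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[letterpaper, margin=1in]{geometry}

\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\sym}{{\mathrm{sym}}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\subrank}{subrank}
\DeclareMathOperator{\fc}{fc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title{Nearly tight bounds on induced matchings in symmetric hypergraphs
and on testing equality in networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An induced matching in a $k$-partite hypergraph is a set of disjoint edges whose
vertices span no further edge. Building on the hashing construction that produces
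large tri-colored sum-free sets, we prove that if $\Phi$ is symmetric and tight,
then the largest induced matching in $\Phi^n$ has size $2^{hn-O(\sqrt n)}$, where $h$
is the largest average marginal entropy of a distribution on $\Phi$. This meets the
slice rank bound, and for symmetric supports it extends Strassen's theorem on tight
tensors from order three to every order. In particular, for every partition $\lambda$
of $k$, the type tensor (Dicke state) of $\lambda$ has asymptotic subrank
$2^{H(\lambda/k)}$. This settles a problem studied by Christandl, Vrana, and Zuiddam
and by Arunachalam, Vrana, and Zuiddam. The same construction answers a question of
Alon, Efremenko, and Sudakov: on any connected graph $G$, deterministically testing
whether the vertices hold equal $n$-bit strings costs $\fc(G)\,n+O(\sqrt n)$ bits,
where $\fc(G)$ is the fractional cut packing number.
\end{abstract}

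\section{Introduction} \label{sec:intro}

The polynomial method of \citet{clp} and \citet{eg} bounds the size of a
solution-free set by the rank of a matrix or tensor. \citet{kleinberg} showed that for
tri-colored sum-free sets in $\F_2^n$ this bound has the correct exponential rate, by
comparing it with a hashing construction of \citet{cw} and \citet{fk}. The comparison
was extended to other moduli by \citet{kss}, and to more colors by \citet{ls}. All of
these results concern induced matchings in powers of a fixed hypergraph.

\begin{definition} \label{def:im}
A \emph{$k$-graph} is a nonempty set $\Phi\subseteq A_1\times\cdots\times A_k$ of
\emph{edges}, where the $A_i$ are finite sets of \emph{vertices}. Edges
$x^{(1)},\ldots,x^{(m)}$ form an \emph{induced matching} if
$(x^{(j_1)}_1,\ldots,x^{(j_k)}_k)\in\Phi$ only when $j_1=\cdots=j_k$. The largest such
$m$ is denoted $m(\Phi)$. We call $\Phi$ \emph{tight} if there are injections
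$\alpha_i:A_i\to\Z$ with $\sum_i\alpha_i(x_i)=0$ for every $x\in\Phi$. We call it
\emph{symmetric} if the $A_i$ coincide and $\Phi$ is closed under permuting the $k$
positions.
\end{definition}

The product of two $k$-graphs has parts $A_i\times A_i'$ and one edge for each pair of
edges. Thus an edge of $\Phi^n$ is a $k\times n$ matrix whose columns lie in $\Phi$, and
its vertices are its rows. Throughout, $k\ge3$, logarithms are to base 2, and $H$ is
Shannon entropy. For a distribution $P$ on $\Phi$ with marginals $P_1,\ldots,P_k$, put
\[
  h(P)=\frac1k\sum_{i=1}^k H(P_i), \qquad h(\Phi)=\max_P h(P).
\]

\citet{strassen} proved that a tight 3-graph satisfies
$\lim_n \frac1n\log m(\Phi^n)=\max_P\min_i H(P_i)$. For $k\geq4$ this formula is false
in general. The 4-graph $\{(a,a,b,b) : a,b\in\{0,1\}\}$ is tight and has uniform
marginals, yet none of its powers has an induced matching of size two. The standard
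test cases in higher order are the \emph{type graphs}. Given a partition
$\lambda=(\lambda_1,\ldots,\lambda_\ell)$ of $k$, let $\Phi_\lambda$ consist of the words
in $\{1,\ldots,\ell\}^k$ in which each symbol $a$ occurs $\lambda_a$ times. The
corresponding tensors are the Dicke states of quantum information theory. The problem,
which comes from the work of \citet{cvz} and was taken up by \citet{avz}, is whether
\begin{equation} \label{eq:type}
  \lim_{n\to\infty} \tfrac1n \log m(\Phi_\lambda^n)=H(\lambda_1/k,\ldots,\lambda_\ell/k)
  \qquad\text{for every }\lambda .
\end{equation}
Equality was proved for $\lambda=(k-1,1)$ by \citet{vc15}, for $\lambda=(2,2)$ by
\citet{cvz}, and for $\lambda=(k/2,k/2)$ with $k$ large and even by \citet{avz}. To our
knowledge the general case has remained open.

We prove~\eqref{eq:type}, and more generally that \emph{every} symmetric tight
$k$-graph satisfies
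\[
  m(\Phi^n)=2^{h(\Phi)n-O(\sqrt n)}.
\]
For a tight $k$-graph without symmetry we do not determine the growth rate of
$m(\Phi^n)$, but we do determine it for the product of all $k!$ permuted copies of $\Phi$.

Our second result concerns a communication problem of \citet{lv} and \citet{aes}, in
which each vertex of a network $G$ holds $n$ bits and the vertices must decide whether
their strings are all equal. \citet{aes} proved a lower bound of $\fc(G)\,n$ bits,
matched it asymptotically for Hamiltonian graphs and some other families, and left
open whether it can be matched for all graphs. We show in Section~\ref{sec:eq} that
it can.

Several ingredients are borrowed. The upper bound is the slice rank argument of
\citet{tao}. The construction follows the one in \citet{kleinberg}. Its extension to
$k$ parts, in which a collision between two edges is weighed by the rank of their
difference, is due to \citet{cvz}. The idea of controlling such collisions by symmetry
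and submodularity of entropy is due to \citet{ls}, who applied it to the solutions of
$a_1+\cdots+a_k=m-1$; Lemma~\ref{lem:slope} adapts their inequality. We apply these
tools to a symmetrized product, which removes all assumptions on $\Phi$ except
tightness, and for the communication problem we combine the hashing with random
deletion of vertices. The closest earlier result to that application is the theorem
of \citet{vc17} that the asymptotic subrank of a graph tensor is given by the minimum
cut. Their degeneration, built from orthogonal representations, offers another route
to the leading term of Theorem~\ref{thm:eq}, although we have not seen this connection
drawn. Our proof does not use it.

\section{Upper Bound} \label{sec:ub}

The upper bound holds for an algebraic relaxation of the induced matching number.

\begin{definition} \label{def:subrank}
A \emph{tensor} over a field $\F$ is a function $T:A_1\times\cdots\times A_k\to\F$, viewed
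as an element of $\F^{A_1}\otimes\cdots\otimes\F^{A_k}$. Its \emph{subrank} is the largest
$m$ for which linear maps $\F^{A_i}\to\F^m$ carry $T$ to
$\sum_{j=1}^m e_j\otimes\cdots\otimes e_j$. Its \emph{asymptotic subrank} is
$\lim_n \subrank(T^{\otimes n})^{1/n}$.
\end{definition}

If $T$ has support $\Phi$, then $T^{\otimes n}$ has support $\Phi^n$. Its restriction to the
vertices of an induced matching is diagonal with nonzero diagonal entries, so
$m(\Phi^n)\le\subrank(T^{\otimes n})$.

\begin{theorem} \label{thm:ub}
Let $\Phi$ be a $k$-graph whose parts have at most $a$ elements, and let $T$ be a tensor
with support $\Phi$ over any field. Then
$\subrank(T^{\otimes n})\le k(n+1)^a\,2^{h(\Phi)n}$.
\end{theorem}

\begin{proof}
The slice rank of a tensor is the least number of terms of the form
$f(x_i)\,g((x_j)_{j\ne i})$, with $i$ depending on the term, whose sum is the tensor. It
cannot increase under linear maps of the $k$ factors, and a diagonal tensor with $m$
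nonzero entries has slice rank $m$ \citep{tao}. It therefore suffices to bound the
slice rank of $T^{\otimes n}$.

Call a word in $A_i^n$ \emph{light} if its empirical distribution has entropy at most
$h(\Phi)$. There are at most $(n+1)^a$ empirical distributions $\nu$, each shared by at
most $2^{H(\nu)n}$ words, so $A_i^n$ has at most $(n+1)^a2^{h(\Phi)n}$ light words. The
columns of an edge of $\Phi^n$ have an empirical distribution $P$ with $h(P)\le h(\Phi)$,
so some row of the edge is light. Assign each edge to one of its light rows. The
entries of $T^{\otimes n}$ assigned to a given vertex form a single term of the
required kind.
\end{proof}

For $\sigma\in S_k$ and an edge $x$, write $x^\sigma=(x_{\sigma(1)},\ldots,x_{\sigma(k)})$,
and use the same notation for sets of edges. Define
\[
  \Phi^{\sym}=\prod_{\sigma\in S_k}\Phi^\sigma .
\]
Since $h(\Phi^\sigma)=h(\Phi)$ and entropy is subadditive, $h(\Phi^{\sym})\le k!\,h(\Phi)$.
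Theorem~\ref{thm:ub} thus gives
\begin{equation} \label{eq:ub}
  m(\Phi^n)\le n^{O(1)}\,2^{h(\Phi)n},\qquad
  m\bigl((\Phi^{\sym})^n\bigr)\le n^{O(1)}\,2^{k!\,h(\Phi)n}.
\end{equation}
Here and below, implied constants may depend on $\Phi$ (or on $G$) but not on $n$.

\section{Lower Bound} \label{sec:lb}

We first isolate the hashing step, which will be used twice. It relies on the sphere
construction of \citet{behrend}, in its standard form for the equation stating that
one variable is the average of $k-1$ others; see also \citet{ruzsa}.

\begin{theorem}[Behrend] \label{thm:behrend}
For each $k\ge3$ there is a constant $C_k$ such that, for every $M\ge2$, some set
$B\subseteq\Z/M\Z$ of size at least $2^{-C_k\sqrt{\log M}}M$ contains no solution of
$\beta_1+\cdots+\beta_{k-1}=(k-1)\beta_k$ other than those with
$\beta_1=\cdots=\beta_k$.
\end{theorem}

Let $c\geq1$ and $N$ be integers. Suppose $\Gamma$ is a $k$-graph whose vertices are
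vectors in $\{-c,\ldots,c\}^N$, and that $x_1+\cdots+x_k=0$ for every $x\in\Gamma$. We
regard the $k$ parts as disjoint. For $x,y\in\Gamma$, put
\[
  S(x,y)=\{i : x_i\ne y_i\},\qquad
  r(x,y)=\text{the rank over $\Q$ of the $k\times N$ matrix } y-x .
\]
Call $y$ a \emph{rival} of $x$ if $y\ne x$ and $y_i=x_i$ for some $i$.

\begin{lemma} \label{lem:hash}
Let $E\subseteq\Gamma$, let $q_1,\ldots,q_k\in(0,1]$, and let $M>k!\,(2c)^k$ be prime.
Suppose that every $x\in E$ satisfies
\begin{equation} \label{eq:rivals}
  \sum_{y\in\Gamma \text{ a rival of } x} M^{-r(x,y)}\prod_{i\in S(x,y)}q_i\;\le\;\frac12 .
\end{equation}
Then $m(\Gamma)\ge\frac12\,|E|\,q_1\cdots q_k\,M^{-(k-2)}\,2^{-C_k\sqrt{\log M}}$.
\end{lemma}

\begin{proof}
Take $B$ from Theorem~\ref{thm:behrend}. Choose $w\in(\Z/M\Z)^N$ and
$u_1,\ldots,u_{k-1}\in\Z/M\Z$ uniformly and independently, and hash a vertex $v$ of the
$i$th part to $g_i(v)$, where
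\[
  g_i(v)=u_i+\langle w,v\rangle\quad(i<k),\qquad
  g_k(v)=\frac{u_1+\cdots+u_{k-1}-\langle w,v\rangle}{k-1}.
\]
The division is allowed because $M$ is a prime greater than $k$. Every edge satisfies
$\sum_{i<k}g_i(x_i)=(k-1)g_k(x_k)$, so if its $k$ hash values all lie in $B$, they are equal.

Next, mark each vertex of the $i$th part with probability $q_i$, independently of
everything else. Say that an edge \emph{survives} if each of its vertices is marked and
hashes into $B$. Let $Z$ be the set of surviving edges of $E$ that have no surviving
rival in $\Gamma$. Then $Z$ is an induced matching. Indeed, suppose
$z^{(1)},\ldots,z^{(k)}\in Z$ and $y=(z^{(1)}_1,\ldots,z^{(k)}_k)\in\Gamma$. Then $y$
survives and shares a vertex with each $z^{(i)}$, so it equals each $z^{(i)}$.

Fix $x\in E$. For every value of $w$, the hashes $g_1(x_1),\ldots,g_{k-1}(x_{k-1})$ are
independent and uniform, and if they are equal then $g_k(x_k)$ has the same value. So,
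conditionally on any value of $w$, the edge $x$ survives with probability
\[
  \pi=q_1\cdots q_k\,|B|\,M^{-(k-1)} .
\]
In particular $w$ is still uniform when we condition on the survival of $x$.

If $x$ and a rival $y$ both survive, their shared vertex forces all their hash values
to agree. Hence $\langle w,y_i-x_i\rangle=0$ for all $i$. Every minor of $y-x$ has absolute
value at most $k!\,(2c)^k<M$, so this system has rank $r(x,y)$ modulo $M$. In addition,
the vertices $y_i$ with $i\in S(x,y)$ must be marked. Thus, given that $x$ survives, the
probability that $y$ survives is at most the corresponding term of~\eqref{eq:rivals}.
By the union bound $\Pr(x\in Z)\ge\pi/2$, and therefore $\E|Z|\ge\pi|E|/2$.
\end{proof}

\begin{theorem} \label{thm:lb}
Every tight $k$-graph $\Phi$ satisfies
$m((\Phi^{\sym})^n)\ge 2^{k!\,h(\Phi)n-O(\sqrt n)}$. If $\Phi$ is also symmetric, then
$m(\Phi^n)\ge2^{h(\Phi)n-O(\sqrt n)}$.
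\end{theorem}

By~\eqref{eq:ub}, both bounds are sharp up to a factor $2^{O(\sqrt n)}$. The second
follows from the first. If $\Phi$ is symmetric then $\Phi^{\sym}=\Phi^{k!}$, which handles
exponents divisible by $k!$, and appending a fixed column to every edge of an induced
matching shows that $m(\Phi^n)$ is nondecreasing in $n$. We now prove the first bound.

Use the injections $\alpha_i$ to identify the vertices of $\Phi$ with integers, so that
every edge has sum zero. Let $c\ge1$ bound their absolute values. Choose $P$ with
$h(P)=h(\Phi)$, and choose an edge of $\Phi^n$ in which the number of columns equal to $e$
is within 1 of $nP(e)$, for each $e\in\Phi$. Let $X_i$ be the set of all rearrangements of
its $i$th row. By Stirling's formula, $\log|X_i|\ge nH(P_i)-O(\log n)$. Put
\[
  \Gamma_0=\Phi^n\cap(X_1\times\cdots\times X_k).
\]
The group $S_n$ acts on $\Gamma_0$ by permuting columns, with at most $(n+1)^{|\Phi|}$
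orbits. Let $E_0$ be a largest orbit, and define
\[
  \Gamma=\prod_{\sigma\in S_k}\Gamma_0^\sigma,\qquad E=\prod_{\sigma\in S_k}E_0^\sigma .
\]
An edge of $\Gamma$ is a matrix with $k$ rows, made of $k!$ blocks of $n$ columns. After
reordering columns, $\Gamma$ is the $k$-graph induced by $(\Phi^{\sym})^n$ on the vertex
sets $Y_i=\prod_\sigma X_{\sigma(i)}$, so it suffices to bound $m(\Gamma)$ from below. The
sets $Y_i$ have a common size $Y$, and
\begin{equation} \label{eq:sizes}
  \log Y=(k-1)!\sum_{j=1}^k\log|X_j|\ge k!\,h(\Phi)n-O(\log n),\qquad
  |\Gamma|\le D|E|,
\end{equation}
where $D=(n+1)^{k!\,|\Phi|}$. The group $\Pi=(S_n)^{k!}$ permutes columns within blocks.
It preserves $\Gamma$, and it is transitive on $E$ and on each $Y_i$.

To count rivals, we record which linear combinations of their rows agree with those
of a given edge. For a subspace $W\subseteq\Q^k$ and an edge $x$, let $x|_W$ denote the
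linear map $\gamma\mapsto\sum_i\gamma_ix_i$ on $W$, and define
\[
  F(W)=\log\bigl|\{x|_W : x\in E\}\bigr| .
\]
By transitivity of $\Pi$, the sets $\{y\in\Gamma : y|_W=x|_W\}$ with $x\in E$ all have the
same size. There are $2^{F(W)}$ distinct sets of this form and they are disjoint, so
\begin{equation} \label{eq:fiber}
  \bigl|\{y\in\Gamma : y|_W=x|_W\}\bigr|\le D|E|\,2^{-F(W)}\qquad\text{for all }x\in E .
\end{equation}

Let $W_j$ be the span of the all-ones vector and the $j$th standard basis vector $e_j$.
The rows of an edge sum to zero, so $x|_{W_j}$ carries the same information as $x_j$.
Hence $F(W_j)=\log Y$, while $F(\Q^k)=\log|E|$. Define
\[
  t=\frac{\log|E|-\log Y}{k-2},
\]
and note that $0\le t=O(n)$. The purpose of symmetrizing is the following inequality.

\begin{lemma} \label{lem:slope}
If $W\supseteq W_j$ for some $j$, then $\log|E|-F(W)\le t\codim W$.
\end{lemma}

\begin{proof}
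Let $x$ be a uniformly random element of $E$. By transitivity of $\Pi$, the random
variable $x|_W$ is uniform on its range, so its entropy is $F(W)$. The pair
$(x|_W,x|_{W'})$ is equivalent to $x|_{W+W'}$, and each member of the pair determines
$x|_{W\cap W'}$. Submodularity of entropy therefore gives
\[
  F(W)+F(W')\ge F(W+W')+F(W\cap W').
\]
Moreover $F(W)$ is unchanged when the coordinates of $\Q^k$ are permuted. This is because
$E^\tau=\prod_\sigma E_0^{\sigma\tau}$ differs from $E$ only in the order of its blocks.

Fix $j$ and consider $f(W)=F(W)+t\codim W$ on the subspaces containing $W_j$. This
function takes finitely many values and is submodular, so the intersection of two
minimizers is a minimizer. Hence there is a unique minimizer $U$ of least dimension. By
uniqueness, $U$ is invariant under all coordinate permutations fixing $j$.

Suppose $U\ne W_j$. Then some $\gamma\in U$ has $\gamma_a\ne\gamma_b$ with $a,b\ne j$.
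Subtracting from $\gamma$ its image under the transposition $(a\;b)$ shows that
$e_a-e_b\in U$. By invariance this holds for all $a,b\ne j$, and these vectors together
with $W_j$ span $\Q^k$. So $U$ is either $W_j$ or $\Q^k$. Our choice of $t$ makes
$f(W_j)=f(\Q^k)=\log|E|$, and consequently $f(W)\ge\log|E|$ for every $W\supseteq W_j$.
\end{proof}

Now fix $x\in E$. To each rival $y$ of $x$ attach the subspace
\[
  W(y)=\Bigl\{\gamma\in\Q^k : \sum_i\gamma_i(y_i-x_i)=0\Bigr\}.
\]
Its codimension is $r(x,y)\ge1$, and it contains $W_j$ for any $j$ with $y_j=x_j$. It
depends only on which vectors occur as columns of $y-x$. These lie in
$\{-2c,\ldots,2c\}^k$, so at most $K=2^{(4c+1)^k}$ subspaces arise. If $W(y)=W$ then
$y|_W=x|_W$. By~\eqref{eq:fiber} and Lemma~\ref{lem:slope}, at most $D\,2^{t\codim W}$
rivals have $W(y)=W$.

By Bertrand's postulate there is a prime $M$ with
\[
  M>\max\{2KD\,2^t,\;k!\,(2c)^k\},\qquad M\le n^{O(1)}\,2^t .
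\]
Summing over the subspaces $W$ that arise, we get
\[
  \sum_{y\text{ a rival of }x}M^{-r(x,y)}
  \le\sum_W D\Bigl(\frac{2^t}{M}\Bigr)^{\codim W}\le KD\,\frac{2^t}{M}\le\frac12 .
\]
Thus Lemma~\ref{lem:hash} applies with $q_1=\cdots=q_k=1$. Since $\log M=O(n)$, it gives
\[
  m(\Gamma)\ge|E|\,2^{-(k-2)t}\,2^{-O(\sqrt n)}=Y\,2^{-O(\sqrt n)}.
\]
Together with~\eqref{eq:sizes}, this proves Theorem~\ref{thm:lb}. \qed

\begin{corollary} \label{cor:type}
Over any field, a tensor with symmetric tight support $\Phi$ has asymptotic subrank
$2^{h(\Phi)}$. For every partition $\lambda$ of $k$, equation~\eqref{eq:type} holds, and
every tensor with support $\Phi_\lambda$ has asymptotic subrank $2^{H(\lambda/k)}$.
\end{corollary}

\begin{proof}
The first statement combines Theorems~\ref{thm:ub} and~\ref{thm:lb}. The $k$-graph
$\Phi_\lambda$ is symmetric. It is tight because the symbols of every edge add up to
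$s=\sum_a a\lambda_a$, so we may take $\alpha_i(a)=a$ for $i<k$ and $\alpha_k(a)=a-s$. The
marginals of any distribution $P$ on $\Phi_\lambda$ average to $\lambda/k$. By concavity
$h(P)\le H(\lambda/k)$, with equality when $P$ is uniform. So
$h(\Phi_\lambda)=H(\lambda/k)$.
\end{proof}

For example, taking $\lambda=(1,\ldots,1)$ shows that the $k\times k$ determinant and
permanent, viewed as $k$-linear forms in the rows, have the largest possible asymptotic
subrank, namely $k$.

\section{Testing Equality} \label{sec:eq}

Let $G$ be a connected graph with vertex set $\{1,\ldots,k\}$. To avoid confusion with
$k$-graphs, we call its vertices \emph{players} and its edges \emph{links}, and we write
$L$ for the set of links. For a set $C$ of players, $\partial C$ is the set of links
with exactly one end in $C$.

\begin{definition} \label{def:eq}
In an \emph{equality protocol}, each player holds a string in $\{0,1\}^n$. The players
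deterministically exchange bits over links according to a schedule fixed in advance,
and then each accepts or rejects. All must accept if and only if all the strings are
equal. Let $f(n,G)$ be the least total number of bits sent by such a protocol. Define
\[
  \fc(G)=\min\Bigl\{\sum_{e\in L}b_e \;:\; b\ge0,\ \sum_{e\in\partial C}b_e\ge1
  \text{ whenever } \emptyset\ne C\subsetneq\{1,\ldots,k\}\Bigr\}.
\]
\end{definition}

By linear programming duality, $\fc(G)$ is the maximum value of a fractional packing of
cuts.

\begin{theorem} \label{thm:eq}
For every connected graph $G$, we have $\fc(G)\,n\le f(n,G)\le\fc(G)\,n+O(\sqrt n)$.
\end{theorem}

\begin{proof}
The first inequality is that of \citet{aes}. If fewer than $n$ bits cross $\partial C$,
then there are strings $s\ne s'$ for which the all-$s$ input and the all-$s'$ input
produce the same messages on $\partial C$. Everyone would then accept when the players in
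$C$ hold $s$ and the others hold $s'$.

For the second inequality, let $b$ attain $\fc(G)$, let $\kappa$ be a positive integer to
be chosen later, and put $\ell_e=\lceil\kappa b_e\rceil$. For $A\subseteq L$ write
$\ell(A)=\sum_{e\in A}\ell_e$. Put $d_i=\ell(\partial\{i\})$ and $d(C)=\sum_{i\in C}d_i$.
Every cut satisfies $\ell(\partial C)\ge\kappa$, and in particular $d_i\ge\kappa$.

A \emph{labeling} assigns a string $z_e\in\{0,1\}^{\ell_e}$ to each link $e$. Orient the
links arbitrarily. The \emph{view} of player $i$ is the vector in $\{-1,0,1\}^{\ell(L)}$
whose block indexed by $e$ is $z_e$ if $i$ is the tail of $e$, is $-z_e$ if $i$ is the
head, and is zero otherwise. Let $\Gamma$ be the $k$-graph with one edge for each
labeling, consisting of its $k$ views. These views sum to zero, and
$|\Gamma|=2^{\ell(L)}$. We apply Lemma~\ref{lem:hash} with $c=1$, $E=\Gamma$,
\[
  q_i=2^{-(d_i-\kappa)/2},
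\]
and a prime $M=O(2^{\kappa/2})$ that exceeds both $2^{|L|+1}2^{\kappa/2}$ and $k!\,2^k$.

Fix $x\in\Gamma$, and classify its rivals $y$ by the set $A$ of links on which the two
labelings differ. Let $C_1,\ldots,C_p$ be the player sets of the connected components
formed by $A$, ignoring isolated players. Then $S(x,y)=C_1\cup\cdots\cup C_p$. The
nonzero columns of $y-x$ are, up to sign and repetition, the columns of the oriented
incidence matrix of $A$. So $r(x,y)$ equals $r=\sum_j(|C_j|-1)\ge1$.

Since $y$ is a rival, each $C_j$ is a proper subset of the players. The links inside
$C_j$ therefore have total length
$\frac12(d(C_j)-\ell(\partial C_j))\le\frac12(d(C_j)-\kappa)$. At most $2^{\ell(A)}$ rivals
correspond to $A$, so their total contribution to~\eqref{eq:rivals} is at most
\[
  M^{-r}\prod_{j=1}^p 2^{(d(C_j)-\kappa)/2}\cdot2^{-(d(C_j)-\kappa|C_j|)/2}
  =\Bigl(\frac{2^{\kappa/2}}{M}\Bigr)^{r}\le2^{-|L|-1}.
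\]
Summing over $A$ verifies~\eqref{eq:rivals}. As $\sum_id_i=2\ell(L)$, we have
$|\Gamma|\,q_1\cdots q_k=2^{k\kappa/2}$, and the lemma gives
\[
  m(\Gamma)\ge2^{k\kappa/2}\cdot2^{-(k-2)\kappa/2}\cdot2^{-O(\sqrt\kappa)}
  =2^{\kappa-O(\sqrt\kappa)}.
\]

For a suitable $\kappa=n+O(\sqrt n)$, we thus obtain labelings $z(s)$, one for each
$s\in\{0,1\}^n$, whose edges form an induced matching in $\Gamma$. Let $s_i$ be the string
of player $i$. For each link $e$ from $i$ to $j$, player $i$ sends $z_e(s_i)$, and player
$j$ compares it with $z_e(s_j)$. A player accepts if all of its comparisons succeed.
Equal strings are clearly accepted. Conversely, if everyone accepts, the messages form
a labeling in which each player $i$ has the same view as in $z(s_i)$. Because the
matching is induced, $s_1=\cdots=s_k$. The number of bits sent is
$\ell(L)\le\fc(G)\,\kappa+|L|=\fc(G)\,n+O(\sqrt n)$.
\end{proof}

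For example, if $G$ is $d$-regular and $d$-edge-connected, then $b_e=1/d$ is feasible,
and the cuts around single players show that it is optimal. So
$f(n,G)=kn/2+O(\sqrt n)$ whether or not $G$ is Hamiltonian. For the Petersen graph the
cost is $5n+O(\sqrt n)$.

\end{document}
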